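# Hyperfiniteness for Actions of Connected Amenable Groups

Claude

*Autonomous unpublished manuscript*

*Abstract:* It is proved that an almost connected second countable locally compact group is amenable if and only if the orbit equivalence relation of each of its Borel actions is essentially hyperfinite. No freeness is assumed. The proof also applies to triangular groups over local fields. It follows that all Borel actions of solvable linear groups over global fields are hyperfinite, as is the action of $SL_n(\mathbb Z)$ on the flag manifold.

**Introduction**

Weiss [26] asked whether every Borel action of a countable amenable group has a hyperfinite orbit equivalence relation. Kechris [15] showed that every Borel action of a second countable locally compact group has a complete lacunary section, so the question makes sense for these groups as well: one asks whether the relation induced on the section is hyperfinite. (See [13,16] for background.) If the group is amenable, that relation is Borel amenable [13; 24, Proposition 5.6], and so it is hyperfinite off a null set for any given measure [4]. The difficulty is to do without a measure.

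Jackson, Kechris and Louveau [13] gave a positive answer for compactly generated groups of polynomial growth. Countable abelian groups were treated by Gao and Jackson [10], countable locally nilpotent groups by Schneider and Seward [20], and locally compact abelian groups by Cotton [5]. The work closest to ours is that of Conley, Jackson, Marks, Seward and Tucker-Drob [3], who introduced Borel asymptotic dimension. They settled the question for polycyclic groups, and for *free* actions of a large class of countable solvable groups that includes the lamplighter group. To our knowledge it has remained open for connected solvable Lie groups, and for general actions of the lamplighter group. Both cases are settled here.

Our way of dealing with isotropy comes from Ramsay's proof of the existence of lacunary sections for groupoids [19], which builds on ideas of Forrest, Gootman–Rosenberg and Renault. He constructs sections near points where the isotropy is continuous, removes the open set so obtained, and starts again on the closed remainder. We apply this procedure to the Lie algebra of the isotropy. It then stops after a bounded number of steps, and the local sections are regular enough for dimension theory. Some definitions are needed before the results can be stated.

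All groups are second countable, locally compact and Hausdorff, and a Lie group may be disconnected or discrete. A group is *almost connected* if its quotient by the identity component is compact. A Borel equivalence relation is *hyperfinite* if it is an increasing union of a sequence of Borel equivalence relations with finite classes. It is *essentially hyperfinite* if it is Borel reducible to a hyperfinite one. For relations with countable classes the two notions agree [6]. We apply these words to an action when they apply to its orbit relation. A subset $T$ of a $G$-space is *lacunary* if there is a neighborhood $V$ of the identity $e$ such that $Vt\cap T=\{t\}$ for all $t\in T$.

**Definition.** (Cf. [3]) A Borel action of $G$ on a standard Borel space $X$ has *dimension at most $n$* if for every compact $K\subseteq G$ there are a compact $L\subseteq G$ and a Borel map $\lambda$ from $X$ to a standard Borel space such that $\lambda$ takes at most $n+1$ values on each set $Kx$, and $\lambda(x)=\lambda(x')$ implies $x'\in Lx$.

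**Definition.** A *gauge* on a group $H$ is a function $|\cdot|:H\to\{0\}\cup[1,\infty)$ that vanishes exactly at $e$, satisfies $|h^{-1}|=|h|$ and $|hh'|\le|h|+|h'|$, and has the following property. There is a constant $c$ such that for every $R\ge1$ the ball $\{|h|\le R\}$ is a compact neighborhood of $e$, and $c$ translates of it cover $\{|h|\le2R\}$.

Since the balls are symmetric, left and right translates serve equally well. A gauge is bounded on compact sets.

**Theorem A.** An almost connected group is amenable if and only if all of its Borel actions are essentially hyperfinite.

This will be deduced from a more general statement.

**Theorem B.** Let $N$ be a closed normal subgroup of $G$. Suppose that

i) $G/N$ is a Lie group that has a gauge;

ii) $N$ has a gauge such that for every compact $L\subseteq G$ there is a constant $C$ with $|gng^{-1}|\le C|n|$ for all $g\in L$ and $n\in N$.

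Then there is a finite bound for the dimensions of all Borel actions of all closed subgroups of $G$, and all these actions are essentially hyperfinite.

**Corollary C.** If $\Bbbk$ is a global field, every Borel action of a virtually solvable subgroup of $GL_n(\overline\Bbbk)$ is hyperfinite.

The lamplighter groups $(\mathbb Z/p)\wr\mathbb Z$, for $p$ prime, and the Baumslag–Solitar groups $BS(1,m)$ are examples.

**Corollary D.** Let $\Gamma$ be a discrete subgroup of a group $G$, and let $P$ be a closed, almost connected, amenable subgroup of $G$. Then the action of $\Gamma$ on $G/P$ is hyperfinite.

This applies to the action of any discrete subgroup of a connected semisimple Lie group with finite center on the Furstenberg boundary, and in particular to $SL_n(\mathbb Z)$ acting on the full flags in $\mathbb R^n$. For $n=2$ that example is in [13]. We do not settle Weiss's question for arbitrary amenable groups.

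Besides standard facts, we use the following two results of [3, Sections 3 and 7]. Call a Borel metric, with $\infty$ allowed as a value, *proper* if its balls of finite radius are finite. It has *finite Borel asymptotic dimension* if there is an $n$ such that, for every $r$, some Borel equivalence relation with uniformly bounded classes has at most $n+1$ classes meeting any given ball of radius $r$.

(H1) For a proper Borel metric of finite Borel asymptotic dimension, the relation of being at finite distance is hyperfinite.

(H2) For a decreasing sequence of such metrics, the union of these relations is hyperfinite.

## 1. Proof of Theorem B

Write $Q=G/N$, let $\pi:G\to Q$ be the quotient map, and let $k=\dim Q$. We would like to divide the $G$-space $X$ by $N$ and let $Q$ act on the quotient, but $X/N$ is usually not a reasonable space. As a substitute we use the spectrum $Y$ of an algebra of sequences of Borel functions that are more and more nearly $N$-invariant. It is a compact $Q$-space of finite covering dimension. We find well separated open "marker" sets in $Y$ and carry them back to $X$.

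The space $Y$ is modeled on the Higson corona, whose dimension is bounded by the asymptotic dimension [7]. The markers are related to the long thin covers for flows of [1,14], and the use of dimension theory to control a greedy construction is taken from that work; see also [12,23] for discrete groups and [9] for free actions of Lie groups. We must allow a Lie group with arbitrary isotropy, and this is where the method of [19] enters.

We begin with the markers. In Lemmas 1 through 4, $Q$ is any Lie group of dimension $k$, acting continuously on a compact metric space $Y$ with $\dim Y\le d$. Let $\mathfrak q$ be its Lie algebra, and let $\mathfrak h(y)$ be the Lie algebra of the stabilizer of $y$. The set of pairs $(y,\xi)$ with $\xi\in\mathfrak h(y)$ is closed, and Grassmannians are compact. Hence the invariant sets
$$Y_p=\{y:\dim\mathfrak h(y)\ge p\}$$
are closed. Fix $p$ and put $\Sigma=Y_p\setminus Y_{p+1}$.

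By a *slice* we mean a locally compact lacunary set $T\subseteq\Sigma$ such that $UT'$ is open in $\Sigma$ whenever $U$ is open in $Q$ and $T'$ is open in $T$. Relatively open subsets of slices are slices.

**Lemma 1.** Every point $y$ of $\Sigma$ lies in a slice.

**Proof.** Let $\mathcal D$ be the linear span of the functions $z\mapsto\int\varphi(q)f_0(q^{-1}z)\,dq$, where $\varphi\in C_c^\infty(Q)$ and $f_0\in C(Y)$ are real and $dq$ is left Haar measure. This space is invariant under $Q$ and separates points. For $f\in\mathcal D$, the function $f(qz)$ is smooth in $q$, with derivatives jointly continuous in $(q,z)$. Write $D_zf(\xi)$ for the derivative of $f(\exp(s\xi)z)$ at $s=0$.

Suppose $D_yf(\xi)=0$ for all $f\in\mathcal D$. Applying this to translates of $f$ shows that $f(\exp(s\xi)y)$ is constant in $s$, so $\xi\in\mathfrak h(y)$. Thus there is an $f:Y\to\mathbb R^{k-p}$, with components in $\mathcal D$, such that $D_yf$ is onto and has kernel $\mathfrak h(y)$. Choose a complement $\mathfrak w$ to $\mathfrak h(y)$ in $\mathfrak q$.

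For $z\in\Sigma$ near $y$, the map $D_zf$ is invertible on $\mathfrak w$. Its kernel contains $\mathfrak h(z)$ and has the same dimension, so the two are equal. Hence $\mathfrak h(z)$ is a complement to $\mathfrak w$ that varies continuously with $z$. Apply the inverse function theorem, with $z$ as a parameter, to the map $w\mapsto f(\exp(w)z)$ on $\mathfrak w$ and to the map $w+\xi\mapsto\exp(w)\exp(\xi)$ on $\mathfrak w\oplus\mathfrak h(z)$. We obtain a ball $W$ about $0$ in $\mathfrak w$, a neighborhood $V$ of $e$, and an open neighborhood $O$ of $y$ in $\Sigma$ such that for every $z\in O$:

a) $w\mapsto f(\exp(w)z)$ is one-one on $W$ and has invertible differential there;

b) $V\subseteq\exp(W)\exp(\mathfrak h(z))$.

Set $T=\{z\in O:f(z)=f(y)\}$, a locally compact set. Suppose $t\in T$, $q\in V$ and $qt\in T$. By b), $qt=\exp(w)t$ with $w\in W$, and a) forces $w=0$. So $T$ is lacunary.

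Now let $u\in U$ and $t\in T'$, and suppose $uz_n\to ut$ in $\Sigma$. By a) and the implicit function theorem, there are $w_n\to0$ such that $f(\exp(w_n)z_n)=f(y)$ for large $n$. The points $t_n=\exp(w_n)z_n$ converge to $t$, so they eventually lie in $T'$. Then $uz_n=u\exp(-w_n)t_n\in UT'$ for large $n$. Hence $UT'$ is open in $\Sigma$.

We need two facts about separable metric spaces [8, Chapter 1]. A countable union of closed sets of dimension at most $n$ has dimension at most $n$. In a space of dimension zero, disjoint closed sets are separated by a clopen set. Lacunarity allows the usual decomposition into sets of dimension zero to be made invariant.

**Lemma 2.** If $T_1,\dots,T_b$ are slices, there are invariant sets $Z_0,\dots,Z_d\subseteq\Sigma$ that cover $\bigcup_aQT_a$ and satisfy $\dim(Z_l\cap T_a)\le0$ for all $l$ and $a$.

**Proof.** Let $T$ be the disjoint union of the $T_a$, with the relation of lying in the same orbit. Choose one neighborhood $V$ that shows every $T_a$ to be lacunary. Let $C\subseteq T_a$, $C'\subseteq T_{a'}$ and $P\subseteq Q$ be compact, with $PP^{-1}\cup P^{-1}P\subseteq V$. The set $\{(t,t')\in C\times C':t'\in Pt\}$ is compact, and both of its projections are one-one. So it is the graph of a homeomorphism between compact subsets of $T$. The orbit relation on $T$ is a countable union of such graphs.

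Suppose $A\subseteq T$ is saturated and $\dim A\le n$, where $n\geq 1$. Choose a countable base for $A$ whose members have boundaries, in $A$, of dimension at most $n-1$. Let $A'$ be the saturation of the union of these boundaries. Each of our homeomorphisms carries the part of $A$ in its domain onto the part of $A$ in its range. Therefore $A'$ is a countable union of closed subsets of $A$ of dimension at most $n-1$, and so $\dim A'\le n-1$. The base restricts to a clopen base on $A\setminus A'$, so that set has dimension at most zero.

Starting with $A=T$ and repeating, we write $T$ as a union of $d+1$ saturated sets of dimension at most zero. Take the $Z_l$ to be their saturations in $\Sigma$.

For the next two lemmas, fix a compact symmetric set $K\subseteq Q$ containing $e$, an open symmetric neighborhood $U$ of $e$, and an open cover $O_1,\dots,O_m$ of $Y$. A *marker system* is a family of open sets $M_i\subseteq O_i$, $1\le i\le m$, such that $KM_i\cap M_{i'}=\emptyset$ whenever $i\ne i'$. Its *range* is the open set $\bigcup_iUKUM_i$. Notice that no condition relates $M_i$ to its own translates.

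**Lemma 3.** Every compact set $C\subseteq\Sigma$ is covered by the ranges of $d+1$ marker systems.

**Proof.** By Lemma 1 and compactness, there are slices $T_a\subseteq O_{i(a)}$, $1\le a\le b$, and relatively open sets $T'_a\subseteq T_a$ with compact closure in $T_a$, such that the sets $UT'_a$ cover $C$. Let $Z$ be one of the sets given by Lemma 2. It suffices to find a marker system whose range contains $C\cap Z$.

Choose a clopen subset $F_a$ of $Z\cap T_a$ that contains $Z\cap T'_a$ and lies in a compact subset of $T_a$. Then $F_a$ is closed in $Z$. Let $E$ be any clopen subset of $F_a$. Because $Z$ is invariant and $K$ is compact, $KE$ is closed in $Z$. Because $Z$ is invariant and $T_a$ is a slice, $KUE$ is open in $Z$.

We can therefore choose clopen sets $E_a\subseteq F_a$ recursively so that
$$F_a\cap\bigcup_{a'<a}KE_{a'}\ \subseteq\ F_a\setminus E_a\ \subseteq\ \bigcup_{a'<a}KUE_{a'}.$$
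Since $K$ is symmetric, $KE_a\cap E_{a'}=\emptyset$ whenever $a\ne a'$. Also $F_a\subseteq\bigcup_{a'\le a}KUE_{a'}$, and hence
$$C\cap Z\subseteq\bigcup_aUF_a\subseteq\bigcup_aUKUE_a.$$

Put $J_i=\bigcup\{E_a:i(a)=i\}$. This is a subset of $O_i$ that is closed in $Z$. The invariance of $Z$ then gives $J_i\cap K\overline{J_{i'}}=\emptyset$ for $i\ne i'$, the closure being taken in $Y$. It remains to enlarge the $J_i$ to open sets. Define continuous functions
$$u_i(y)=\min(1,\operatorname{dist}(y,J_i)),\qquad v_i(y)=\min_{q\in K}u_i(qy),$$
with $u_i=1$ if $J_i$ is empty, and set
$$M_i=\{y\in O_i:u_i(y)<v_{i'}(y)\text{ for all }i'\ne i\}.$$
Then $M_i$ is open and contains $J_i$. If $y\in M_i$ and $qy\in M_{i'}$, with $q\in K$ and $i\neq i'$, we would have
$$u_i(y)<v_{i'}(y)\le u_{i'}(qy)<v_i(qy)\le u_i(y).$$
Thus the $M_i$ form a marker system.

**Lemma 4.** The space $Y$ is covered by the ranges of $(k+1)(d+1)$ marker systems.

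**Proof.** We have $Y_{k+1}=\emptyset$ and $Y_0=Y$. Suppose that $Y_{p+1}$ has been covered by ranges. The part of $Y_p$ outside those ranges is a compact subset of $Y_p\setminus Y_{p+1}$, so by Lemma 3 it is covered by $d+1$ more. Do this for $p=k,k-1,\dots,0$.

We return to the group $G$ of Theorem B. Every Borel $G$-space embeds equivariantly as a Borel subset of a compact metrizable $G$-space [25]. So, until the last paragraph of this section, we assume that $X$ is compact and metrizable and that the action is continuous.

By a *length* we mean a continuous, symmetric, subadditive function $\mu:G\to[0,\infty)$ with $\mu(e)=0$ for which the sets $\{\mu\le t\}$ are compact. Put
$$\rho_\mu(x,x')=\min\{\mu(g):gx=x'\},$$
with the value $\infty$ for points in different orbits. Let $\kappa_\mu(t)$ be the least number of sets $P$ needed to cover $\{\mu\le t\}$, subject to $\mu(gh^{-1})\le1$ for $g,h\in P$. This number is finite by compactness. The next lemma is a form of the known existence of maximal lacunary sections; cf. [21].

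**Lemma 5.** For every length $\mu$ there is a Borel set $S\subseteq X$ with the following properties, all distances being measured by $\rho_\mu$.

i) Distinct points of $S$ are more than $1$ apart, and each point of $X$ is within $2$ of $S$.

ii) At most $\kappa_\mu(t)$ points of $S$ are within $t$ of a given point. Moreover, $S$ can be partitioned into $\kappa_\mu(t)$ Borel sets in each of which distinct points are more than $t$ apart.

iii) For Borel $S'\subseteq S$, the function $\beta_{S'}(x)=\max(0,3-\rho_\mu(x,S'))$ is Borel and satisfies $|\beta_{S'}(gx)-\beta_{S'}(x)|\le\mu(g)$.

**Proof.** Let $W=\{\mu\le1\}$. Take a lacunary Borel set meeting every orbit [15,19], and let $X_0$ be the union of its translates by a countable dense subgroup of $G$. Then $WX_0=X$, and $X_0$ meets each orbit in a countable set. By the Lusin–Novikov theorem, $LS'$ is Borel whenever $L\subseteq G$ is compact and $S'\subseteq X_0$ is Borel.

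Each of the translates is lacunary, so on it the graph joining distinct points at distance at most $1$ is locally finite. A locally finite Borel graph has a countable Borel coloring, and $\Delta+1$ colors suffice if the degrees are at most $\Delta$ [17]. Hence $X_0$ is a union of Borel sets $S'_1,S'_2,\dots$ in each of which distinct points are more than $1$ apart. Put $S_n=S'_n\setminus W(S_1\cup\dots\cup S_{n-1})$ and $S=\bigcup S_n$. Then $X_0\subseteq WS$, and i) follows.

If $P$ is as in the definition of $\kappa_\mu(t)$, then $Px$ contains at most one point of $S$. This and the coloring theorem give ii). For iii), observe that $\{x:\rho_\mu(x,S')\le t\}=\{\mu\le t\}S'$, and use the triangle inequality.

Fix a length $\ell$ on $G$ [22], and write $L_t=\{\ell\le t\}$. Let $B_R$ denote the ball of radius $R$ for the gauge on $N$. For integers $j\ge4$, we make motion along $N$ cheap by setting
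$$\ell_j(g)=\inf\Big\{\sum_{a=1}^b\big(\ell(g_a)+|n_a|/j\big):g=g_1n_1\cdots g_bn_b,\ g_a\in G,\ n_a\in N\Big\}.$$

**Lemma 6.** Each $\ell_j$ is a length, and $\kappa(t)=\sup_j\kappa_{\ell_j}(t)$ is finite for every $t$.

**Proof.** The function $\ell_j$ is symmetric and subadditive, and it is continuous because $\ell_j\le\ell$. If $\ell_j(g)\le t$, take a factorization of cost at most $t+1$ and move all the $g_a$ to the left. Each $n_a$ is conjugated by an element of $L_{t+1}$. By hypothesis ii) of the theorem,
$$\{\ell_j\le t\}\subseteq L_{t+1}B_{Cj},$$
where $C$ depends only on $t$. In particular $\ell_j$ is a length.

Cover $L_{t+1}$ by finitely many sets $L_{1/4}h$. For these $h$ we have $hB_{Cj}\subseteq B_{C'j}h$, with $C'$ independent of $j$. The ball $B_{C'j}$ is covered by right translates of $B_{j/4}$, in a number bounded independently of $j$. So $\{\ell_j\le t\}$ is covered by a bounded number of right translates of $L_{1/4}B_{j/4}$. Since $\ell_j\le1/2$ on that set, the lemma follows.

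Now consider uniformly bounded sequences $f=(f_j)_{j\ge4}$ of complex Borel functions on $X$ that have the following property:

$(*)$ For every $\varepsilon>0$ there is a neighborhood $V$ of $e$ in $G$ such that, for each compact $B\subseteq N$ and all sufficiently large $j$, we have $|f_j(gx)-f_j(x)|\le\varepsilon$ for all $g\in VB$ and $x\in X$.

Identify two sequences if their difference tends uniformly to zero. The result is a commutative unital $C^*$-algebra $\mathcal A$, with norm $\limsup_j\sup_x|f_j(x)|$. Since $N$ is normal, $G$ acts on $\mathcal A$ by translation. By $(*)$ this action is strongly continuous and $N$ acts trivially.

Let $\mathcal B$ be a separable invariant unital $C^*$-subalgebra of $\mathcal A$. Its spectrum $Y$ is a compact metrizable $Q$-space. For $j_n\to\infty$ and $x_n\in X$, write $(j_n,x_n)\to y$ if $f_{j_n}(x_n)\to f(y)$ for all $f\in\mathcal B$. Three facts will be used.

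First, by separability every such sequence has a convergent subsequence.

Second, every $y\in Y$ is a limit. Indeed, take $f\in C(Y)$ of norm $1$ with $|f|=1$ only at $y$. Choose $(j_n,x_n)$ with $|f_{j_n}(x_n)|\to1$, and pass to a convergent subsequence.

Third, if $(j_n,x_n)\to y$ and $g_n\to g$, then $(j_n,g_nx_n)\to\pi(g)y$. This follows from $(*)$.

**Lemma 7.** There is a number $d$, independent of $X$, such that every finite subset of $\mathcal A$ lies in a subalgebra $\mathcal B$ as above whose spectrum has dimension at most $d$.

**Proof.** Let $\sigma(q)$ be the distance from $e$ to $q$ in a right invariant Riemannian metric on $Q$, truncated at $1$, and equal to $1$ off the identity component. Comparison with the Euclidean metric in a chart gives a constant $c_0$ such that, for all small $\eta$, the set $\{\sigma\le3\eta\}$ is a union of $c_0$ sets of diameter at most $\eta$. Put $d+1=c_0\kappa(3)$. For small $\eta$ and integers $R\geq 4$, the length
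$$\mu_R=\max(\ell_R,\eta^{-1}\sigma\circ\pi)$$
satisfies $\kappa_{\mu_R}(3)\le d+1$, as one sees by intersecting the members of the two covers.

Let a finite set $\mathcal F\subseteq\mathcal A$ and $\varepsilon>0$ be given. Take a relatively compact $V$ that satisfies $(*)$ for all $f\in\mathcal F$, and fix $\eta$ so small that $\{\sigma\le3\eta\}\subseteq\pi(V)$. For each $R$, the compact set $\{\mu_R\le3\}$ lies in $VB$ for some compact $B\subseteq N$. Hence we can let $R(j)$ tend to infinity so slowly that, for all large $j$,
$$|f_j(gx)-f_j(x)|\le\varepsilon\qquad(f\in\mathcal F,\ x\in X,\ \mu_{R(j)}(g)\le3).$$

Let $S_j$ be given by Lemma 5 for $\mu_{R(j)}$. Choose a bounded subset of $\mathbb C^{\mathcal F}$ containing all the vectors $(f_j(x))_{f\in\mathcal F}$, and partition it into finitely many Borel sets $\Delta_a$ of diameter at most $\varepsilon$. Let $S_{j,a}$ be the set of points of $S_j$ whose vector lies in $\Delta_a$, and put $w_{a,j}=\beta_{S_{j,a}}$. By Lemma 5 iii), and because $R(j)\to\infty$, the sequence $w_a=(w_{a,j})_j$ satisfies $(*)$.

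At every point of $X$ some $w_{a,j}$ is at least $1$, and at most $d+1$ of them are nonzero. For large $j$, wherever $w_{a,j}>0$ each $f_j$ is within $\varepsilon$ of the corresponding coordinate of a point of $\Delta_a$. Suppose $\mathcal B$ contains $\mathcal F$ and the $w_a$. Passing to limits, we see that the open sets $\{w_a>0\}$ cover $Y$, that no point lies in more than $d+1$ of them, and that each $f\in\mathcal F$ varies by at most $3\varepsilon$ on each of them.

Now begin with the invariant unital $C^*$-algebra generated by the given finite set. It is separable because the action is strongly continuous. Adjoin the $w_a$ for every finite subset $\mathcal F$ of a countable dense set and every rational $\varepsilon>0$, and again form the invariant $C^*$-algebra generated. Repeat this countably many times, using increasing dense sets, and let $\mathcal B$ be the closure of the union. Every open cover of its spectrum is refined by one of the covers just described, so the spectrum has dimension at most $d$.

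**Final steps in the proof:** Let $A_r$ be the ball of radius $r$ for the gauge on $Q$, and let $c$ be the constant of that gauge. Given a compact set $K_0\subseteq G$, choose $r\ge2$ with $\pi(K_0)\subseteq A_r$, and a compact set $L\subseteq G$ with $\pi(L)=A_{2r}$. Set
$$E_0=LK_0K_0^{-1}L^{-1},\qquad t=6+\max_{E_0}\ell,\qquad m=\kappa(t).$$

For each $j$, apply Lemma 5 to $\ell_j$ and write $\rho_j=\rho_{\ell_j}$. Partition the resulting set into Borel sets $S_{j,1},\dots,S_{j,m}$, some possibly empty, in each of which distinct points are more than $t$ apart. It is essential that $m$ does not depend on $j$. The sequences $o_i=(\beta_{S_{j,i}})_j$ belong to $\mathcal A$, and $\max_io_i\ge1$. Lemma 7 gives an algebra $\mathcal B$ containing them, with spectrum $Y$ of dimension at most $d$. The sets $O_i=\{o_i>0\}$ form an open cover of $Y$.

Apply Lemma 4 with $K=A_r$ and with $U$ the interior of $A_1$. We obtain marker systems $(M_{\alpha,i})_{i\le m}$ for $1\le\alpha\le(k+1)(d+1)$. Since $UKU\subseteq A_{2r}$, every $y\in Y$ is moved into some $M_{\alpha,i}$ by an element of $\pi(L)$. By compactness there are a finite set $F\subseteq L$ and nonnegative functions $h_{\alpha,i}\in C(Y)$, vanishing off $M_{\alpha,i}$, such that each $y$ satisfies $h_{\alpha,i}(\pi(g)y)>1$ for some $g\in F$ and some $\alpha,i$. Represent $h_{\alpha,i}$ by a sequence of real Borel functions $h_{\alpha,i,j}$, and put
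$$H^j_{\alpha,i}=\{x:h_{\alpha,i,j}(x)>1\},\qquad E=E_0\cap\pi^{-1}(A_r).$$

We claim that the following hold for all large $j$.

(1) Every $x\in X$ satisfies $gx\in H^j_{\alpha,i}$ for some $g\in F$ and some $\alpha,i$.

(2) Every point of $H^j_{\alpha,i}$ is at $\rho_j$-distance less than $3$ from $S_{j,i}$.

(3) $EH^j_{\alpha,i}\cap H^j_{\alpha,i'}=\emptyset$ whenever $i\ne i'$.

If one of these fails for infinitely many $j$, pass to a convergent sequence of counterexamples, with the indices fixed. In case (1), the limit $y$ has $h_{\alpha,i}(\pi(g)y)\le1$ for all $g\in F$ and all $\alpha,i$. In case (2), it has $h_{\alpha,i}(y)\ge1$ and $o_i(y)=0$, although $M_{\alpha,i}\subseteq O_i$. In case (3), the compactness of $E$ yields $y\in M_{\alpha,i}$ and $q\in A_r$ with $qy\in M_{\alpha,i'}$. Each of these is impossible, and the claim follows.

Fix such a $j$, and order the finitely many triples $(g,\alpha,i)$. Assign to $x\in X$ the first triple that satisfies (1). By (2), and since $t\ge6$, exactly one point of $S_{j,i}$ is at distance less than $3$ from $gx$. Call this point $\lambda(x)$. The map $\lambda$ has a Borel graph, so it is Borel. If $\lambda(x)=\lambda(x')$, then $x'\in F^{-1}\{\ell_j\le6\}Fx$, and the set of group elements appearing here is compact.

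We now count the values of $\lambda$ on a set $K_0x_0$. Let $x=ux_0$ and $x'=u'x_0$, with $u,u'\in K_0$, have triples $(g,\alpha,i)$ and $(g',\alpha',i')$. Both $\pi(gu)$ and $\pi(g'u')$ lie in $A_{4r}$, which is covered by $c^3$ right translates of $A_{r/2}$. Suppose that they lie in the same translate and that $\alpha=\alpha'$. Then $v=g'u'(gu)^{-1}$ belongs to $E$ and carries $gx$ to $g'x'$, so $i=i'$ by (3). Moreover,
$$\rho_j(\lambda(x),\lambda(x'))<3+\ell(v)+3\le t.$$
Both points lie in $S_{j,i}$, so they are equal. Thus $\lambda$ takes at most $c^3(k+1)(d+1)$ values on $K_0x_0$. This bound depends on neither $K_0$ nor $X$.

Next let $S$ be given by Lemma 5 for the length $\ell$. On $S$, the function $\rho_\ell$ is a proper Borel metric. The fibers of the maps $\lambda$ show that it has finite Borel asymptotic dimension. By (H1), the orbit relation restricted to $S$ is hyperfinite. The Lusin–Novikov theorem provides a Borel map sending each $x$ to a point of $S$ in its orbit, so the action is essentially hyperfinite.

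Finally, let $H$ be a closed subgroup of $G$ and let $X'$ be any Borel $H$-space. Embed the induced $G$-space $G\times_HX'$ in a compact metrizable $G$-space $X$. Then $X'$ is a Borel subset of $X$, and for $x\in X'$ we have $gx\in X'$ exactly when $g\in H$. So the orbit relation of $H$ on $X'$ is the restriction of that of $G$. The dimension bound also passes to $X'$: restrict $\lambda$, and intersect the compact sets with $H$. This proves Theorem B.

## 2. Proof of Theorem A and the Corollaries

Let a group of polynomial growth be generated by a compact symmetric neighborhood $W$ of $e$. The Haar measure of $W^n$ then lies between two positive multiples of a fixed power of $n$ [2,11]. Taking maximal disjoint families of translates of balls shows that the word length is a gauge. If the group is a closed normal subgroup of $G$, this gauge satisfies ii) of Theorem B, because the conjugates of $W$ by a compact subset of $G$ all lie in a single power of $W$.

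**Proof of Theorem A.** Let $G$ be almost connected and amenable. By the Gleason–Yamabe theorem it has a compact normal subgroup $C$ such that $G/C$ is a Lie group with finitely many components. Let $N$ be the inverse image in $G$ of the nilradical of the identity component of $G/C$. This is a closed normal subgroup. Since $N/C$ is connected and nilpotent, $N$ is compactly generated and has polynomial growth.

Let $\mathfrak g$ be the Lie algebra of $G/C$, with radical $\mathfrak r$ and nilradical $\mathfrak n$. Since $[\mathfrak g,\mathfrak r]\subseteq\mathfrak n$, the algebra $\mathfrak g/\mathfrak n$ is the direct sum of an abelian algebra and a semisimple one. Amenability makes the latter compact [18, Chapter 3]. So the identity component of $G/N$ has finite index and is a quotient of the product of a vector group and a compact group. Hence $G/N$ is a compactly generated Lie group of polynomial growth, and Theorem B applies.

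If $G$ is almost connected and not amenable, it contains a discrete free group $F_2$ of rank two [18, Chapter 3]. The shift action of $F_2$ on $\{0,1\}^{F_2}$ is not hyperfinite [6]. Its orbit relation is Borel reducible to that of the induced action of $G$, which is therefore not essentially hyperfinite.

Write $T_n(\mathbb F)$ for the group of invertible upper triangular $n\times n$ matrices over $\mathbb F$.

**Lemma 8.** A finite product of groups $T_n(\mathbb F)$, where the $\mathbb F$ are local fields, satisfies the hypotheses of Theorem B.

**Proof.** The hypotheses pass to finite products on taking the maximum of the gauges, so consider one factor. Give $\mathbb F$ an absolute value that satisfies the triangle inequality. Let $N$ consist of the matrices whose diagonal entries have absolute value $1$. The quotient is $\mathbb R^n$ or $\mathbb Z^n$, so i) holds.

We use a homogeneous norm of the kind introduced in [11]. For $x\in N$ put
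$$\nu(x)=\max_{a<b}\big((b-a)!\,|x_{ab}|\big)^{1/(b-a)},$$
with $\nu=0$ if $n=1$. The binomial theorem gives $\nu(xy)\le\nu(x)+\nu(y)$. For $x\ne e$ set $|x|=\max(1,\nu(x),\nu(x^{-1}))$. This function is symmetric and subadditive, and its balls $B_R$, $R\ge1$, are compact neighborhoods of $e$.

Choose $z\in\mathbb F$ with $|z|\ge2$. Conjugation by $\operatorname{diag}(z^n,\dots,z)$ multiplies $\nu$ by $|z|$, so it carries $B_R$ onto $B_{|z|R}$. Finitely many translates of $B_1$ cover $B_{2|z|}$. Applying powers of this automorphism shows that the same number of translates of $B_R$ cover $B_{2R}$, for every $R\ge1$. So we have a gauge.

Conjugation by a diagonal matrix $D$ multiplies the gauge by at most $\max_{a,b}|D_{aa}/D_{bb}|$. Conjugation by $x\in N$ multiplies it by at most $1+2|x|$. Every element of $T_n(\mathbb F)$ is a product $Dx$ with factors depending continuously on it, so ii) holds.

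**Proof of Corollary C.** By the Lie–Kolchin–Mal'cev theorem, the group has a subgroup $\Gamma$ of finite index that is conjugate into $T_n(\overline\Bbbk)$. If each class of a countable Borel equivalence relation is a finite union of classes of a hyperfinite subrelation, the relation is itself hyperfinite [13]. So it suffices to treat $\Gamma\subseteq T_n(\overline\Bbbk)$.

Write $\Gamma$ as the union of subgroups $\Gamma_i$ generated by an increasing sequence of finite symmetric sets. The matrix entries of $\Gamma_i$ lie in the ring of $S$-integers of a finite extension $\Bbbk'$ of $\Bbbk$, for some nonempty finite set $S$ of places containing the archimedean ones. That ring is discrete in $\prod_{v\in S}\Bbbk'_v$, so $\Gamma_i$ is a discrete subgroup of $\prod_{v\in S}T_n(\Bbbk'_v)$. By Lemma 8 and Theorem B, every Borel action of $\Gamma_i$ has finite dimension. Given a Borel action of $\Gamma$, the path metrics of the Schreier graphs of the $\Gamma_i$ thus form a decreasing sequence of proper Borel metrics of finite Borel asymptotic dimension. Now apply (H2).

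**Proof of Corollary D.** Choose a Borel section $s:G/P\to G$. Two points $x$ and $x'$ of $G/P$ lie in the same $\Gamma$-orbit exactly when $\Gamma s(x)$ and $\Gamma s(x')$ lie in the same $P$-orbit in $\Gamma\backslash G$. The action of $P$ is essentially hyperfinite by Theorem A. So the action of $\Gamma$ is essentially hyperfinite, and since its orbits are countable it is hyperfinite.

**References**

[1] A. Bartels, W. Lück and H. Reich, Equivariant covers for hyperbolic groups, *Geom. Topol.* 12 (2008).

[2] E. Breuillard, Geometry of locally compact groups of polynomial growth and shape of large balls, *Groups Geom. Dyn.* 8 (2014).

[3] C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, Borel asymptotic dimension and hyperfinite equivalence relations, *Duke Math. J.* 172 (2023).

[4] A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation, *Ergodic Theory Dynam. Systems* 1 (1981).

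[5] M. Cotton, Abelian group actions and hypersmooth equivalence relations, *Ann. Pure Appl. Logic* 173 (2022).

[6] R. Dougherty, S. Jackson and A. S. Kechris, The structure of hyperfinite Borel equivalence relations, *Trans. Amer. Math. Soc.* 341 (1994).

[7] A. Dranishnikov, J. Keesling and V. Uspenskij, On the Higson corona of uniformly contractible spaces, *Topology* 37 (1998).

[8] R. Engelking, *Dimension Theory*, North-Holland, 1978.

[9] U. Enstad, G. Favre and S. Raum, Free actions of polynomial growth Lie groups and classifiable $C^*$-algebras, preprint, 2023.

[10] S. Gao and S. Jackson, Countable abelian group actions and hyperfinite equivalence relations, *Invent. Math.* 201 (2015).

[11] Y. Guivarc'h, Croissance polynomiale et périodes des fonctions harmoniques, *Bull. Soc. Math. France* 101 (1973).

[12] I. Hirshberg and J. Wu, Long thin covers and nuclear dimension, preprint, 2023.

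[13] S. Jackson, A. S. Kechris and A. Louveau, Countable Borel equivalence relations, *J. Math. Log.* 2 (2002).

[14] D. Kasprowski and H. Rüping, Long and thin covers for flow spaces, *Groups Geom. Dyn.* 11 (2017).

[15] A. S. Kechris, Countable sections for locally compact group actions, *Ergodic Theory Dynam. Systems* 12 (1992).

[16] A. S. Kechris, *The Theory of Countable Borel Equivalence Relations*, Cambridge University Press.

[17] A. S. Kechris, S. Solecki and S. Todorcevic, Borel chromatic numbers, *Adv. Math.* 141 (1999).

[18] A. L. T. Paterson, *Amenability*, Amer. Math. Soc., 1988.

[19] A. Ramsay, Lacunary sections for locally compact groupoids, *Ergodic Theory Dynam. Systems* 17 (1997).

[20] S. Schneider and B. Seward, Locally nilpotent groups and hyperfinite equivalence relations, *Math. Res. Lett.* 31 (2024).

[21] K. Slutsky, Lebesgue orbit equivalence of multidimensional Borel flows: a picturebook of tilings, *Ergodic Theory Dynam. Systems* 37 (2017).

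[22] R. A. Struble, Metrics in locally compact groups, *Compositio Math.* 28 (1974).

[23] G. Szabó, The Rokhlin dimension of topological $\mathbb Z^m$-actions, *Proc. London Math. Soc.* 110 (2015).

[24] A. Tserunyan and R. Tucker-Drob, Amenable subrelations of treeable equivalence relations and applications to anti-treeability, arXiv:2610.32038.

[25] V. S. Varadarajan, Groups of automorphisms of Borel spaces, *Trans. Amer. Math. Soc.* 109 (1963).

[26] B. Weiss, Measurable dynamics, *Contemp. Math.* 26 (1984).
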